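\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Reeb periods and generic sub-Laplacians]{Reeb periods are spectral invariants of generic analytic sub-Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A metric on a contact structure of a closed three-manifold determines a Reeb flow and a sub-Laplacian. Colin de Verdi\`ere conjectured that, generically, the spectrum of the sub-Laplacian determines the periods of the Reeb flow. We prove this conjecture in the real-analytic category. For a residual and prevalent set of metrics in every analytic conformal class, an explicit procedure recovers from the spectrum the period and the Floquet multipliers of each closed Reeb orbit. No symmetry is assumed. The main step is to recognize, in the wave trace, the geodesics which spiral around closed Reeb orbits. A disconnected example shows that genericity cannot be dropped from the statement.
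\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\xi$ be an oriented contact structure on a closed three-manifold $M$. A metric $g$ on $\xi$ singles out the contact form $\alpha$ for which $d\alpha|_\xi$ is the area form, and with it two objects. One is the Reeb field $R$, given by
\[
\alpha(R)=1,\qquad \iota_Rd\alpha=0.
\]
The other is the sub-Laplacian, the operator associated with the quadratic form $\int_M|df|_\xi|_g^2\,\alpha\wedge d\alpha$ on $L^2(M,\alpha\wedge d\alpha)$. It has discrete spectrum $0=\lambda_1\le\lambda_2\le\cdots$.

Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT1} suggested that the periods of the closed orbits of $R$ can be read from this spectrum. The conjecture is stated in \cite[Sec.\,14]{CdV1} as follows: ``the periods of the Reeb flow are generically spectral invariants of the sR Laplacian''. Bellini \cite{Bel} proved the spectral invariance of the periods among irregular K-contact forms with Reeb invariant metrics. These live on lens spaces and have two closed orbits, whose periods are given by two heat coefficients. Here we prove the conjecture for generic real-analytic metrics on any contact three-manifold.

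Let $M$, $\xi$ and a metric $g_0$ on $\xi$ be real-analytic, and embed $M$ analytically in $(-1,1)^N$. For small $r>0$ let $M_r\subset\C^N$ be the part of the complexification of $M$ where $|\im x|<r$. Let $\B$ be the Banach space of continuous functions on $\overline{M_r}$ which are holomorphic on $M_r$ and real on $M$. Each analytic function on $M$ belongs to $\B$ if $r$ is small enough. The metric $g_u=e^{2u}g_0$ has contact form $e^{2u}\alpha_0$, so that all analytic contact forms of $\xi$ occur, up to sign. We call a subset of $\B$ \emph{generic} if it is both residual and prevalent \cite{HSY}.

For a closed Reeb orbit $\Gamma$, let $T_\Gamma$ be its period and $\tau_\Gamma$ the trace of its linearized return map. We set
\[
\mathcal R(g)=\{(T_\Gamma,\tau_\Gamma)\,:\,\Gamma\text{ is a primitive closed Reeb orbit}\}.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
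There is a class $\G$ of closed analytic contact sub-Riemannian three-manifolds with these properties.
\begin{itemize}
\item[(i)] For every $(M,\xi,g_0)$ and every small $r$, the set of $u\in\B$ with $g_u\in\G$ is generic.
\item[(ii)] If the sub-Laplacians of $(M,\xi,g)\in\G$ and $(M',\xi',g')\in\G$ have the same spectrum, then $\mathcal R(g)=\mathcal R(g')$. More precisely, there is a bijection between their closed Reeb orbits which preserves periods and Floquet multipliers.
\end{itemize}
\end{theorem}

The two manifolds are not assumed to be diffeomorphic, and the sub-Laplacians may be taken with respect to any smooth volumes. The class $\G$ is dense in the $C^\infty$ topology. However, analyticity is essential in the proof, and we do not obtain a residual set of $C^\infty$ metrics.

The reconstruction is explicit. Let $P_\gamma$ denote the linearized return map of a closed sub-Riemannian geodesic $\gamma$. For $g\in\G$, Melrose's trace formula \cite{Mel,CdV3} shows that the spectrum determines the set of lengths of closed geodesics and, for each length $\ell$, the number
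\[
\D(\ell)=|\det(I-P_\gamma)|,\qquad \text{$\gamma$ of length $\ell$}.
\]
A length is \emph{primitive} if it is not an integer multiple of a smaller one.

\begin{defi}\label{def:det}
A pair $(T,\tau)$ of real numbers, with $T>0$ and $\tau\ne2$, is \emph{detected} if there is a sequence of primitive lengths $\ell_k$ such that
\[
\ell_{k+1}^2-\ell_k^2\to4\pi T,\quad \limsup_{k\to\infty}\frac{\log\D(\ell_k)}k<0,\quad
\frac{\D(2\ell_k)}{\D(\ell_k)}\to4|\tau+2|,\quad \frac{\D(3\ell_k)}{\D(\ell_k)}\to9(\tau+1)^2 .
\]
\end{defi}

\begin{theorem}\label{thm:formula}
For $g\in\G$, the set $\mathcal R(g)$ consists of the detected pairs $(T,\tau)$ such that none of $T/2,T/3,\dots$ is the first entry of a detected pair.
\end{theorem}

We never assume $M$ connected. In this generality some restriction on the metric is needed.

\begin{prop}\label{prop:example}
There are two isospectral closed analytic contact sub-Riemannian three-manifolds, each with three components, whose Reeb flows have different sets of periods.
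\end{prop}

\subsection{Method and earlier work}
Geodesics of large momentum spiral around Reeb orbits \cite{CHT2}. A nondegenerate orbit of period $T$ is surrounded by closed geodesics of lengths $\ell_k\sim2\sqrt{\pi kT}$ \cite{CdV2}, and this is one of the two arguments given for the conjecture in \cite{CdV1}. The obstacle is that lengths come without labels. There can be exponentially many of them, and then one expects a sequence with these asymptotics for every $T$.

We recognize the spirals by their amplitudes. In the analytic case they satisfy $\D(\ell)\le e^{-c\ell^2}$, by Neishtadt's averaging theorem \cite{Nei}. Most of the paper shows that, generically, other geodesics cannot imitate them. Lower bounds on the nondegeneracy of periodic orbits were proved by Kaloshin and Hunt \cite{KH} for maps, and by Canzani and Galkowski \cite{CG} for Riemannian metrics of finite smoothness. The bound of \cite{CG} is $e^{-C\ell^\Omega}$ with $\Omega>2$. We need $e^{-o(\ell^2)}$, for analytic conformal perturbations, and uniformly in a momentum which may be as large as $o(\ell)$.

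We follow \cite{KH} in measuring recurrence by a product of distances. We build the perturbations with H\"ormander's estimates for $\bar\partial$, using as weight a variant of Skoda's potential \cite{Sko} for the complexified geodesic. The link between close returns and resonant multipliers goes back to \cite{CMY}, and the recovery of multipliers from iterates to \cite{Fri}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects estimates for the geodesic flow, and Section~\ref{sec:spirals} treats the spirals. In Section~\ref{sec:holo} we construct holomorphic functions vanishing on a closed geodesic. They are used in Section~\ref{sec:generic}, where $\G$ is defined and shown to be generic. Section~\ref{sec:char} characterizes the spirals, and Section~\ref{sec:trace} proves the statements above. The results that we quote are stated in Appendix~\ref{app}.

\section{The geodesic flow}\label{sec:prelim}
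In this section we describe geodesics of large momentum and define the complexity of a closed geodesic. Throughout, $g=g_u$. The letters $c,C$ denote positive constants which may change from line to line. Unless otherwise stated they depend only on $g_0$, on $r$ and on an upper bound for $\|u\|_\B$. Closed orbits may be multiply covered, and primitive means simply covered.

\subsection{Geodesics of large momentum}
Let $X_1,X_2$ be a local analytic oriented orthonormal frame of $\xi$, so that $[X_2,X_1]=R+a_1X_1+a_2X_2$. The geodesic flow $\varphi_t$ acts on the manifold $S$ of covectors whose restriction to $\xi$ has norm one. Its generator $V$ is the Reeb field of the Liouville form $\lambda$. We write $z=(x,\theta,p)$ for the covector at $x$ which takes the values $\cos\theta,-\sin\theta,p$ on $X_1,X_2,R$, and we call $p$ the \emph{momentum}. Hamilton's equations are
\begin{equation}\label{eq:geo}
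\dot x=e:=\cos\theta\,X_1-\sin\theta\,X_2,\qquad \dot\theta=p+\beta(x,\theta),\qquad \dot p=\sigma(x,\theta).
\end{equation}
Here $\beta=a_1\cos\theta-a_2\sin\theta$, and $\sigma=g([e,R],e)$ is quadratic in $(\cos\theta,\sin\theta)$. The mean of $\sigma$ in $\theta$ is zero, because $R$ preserves $d\alpha$.

Thus $S$ is the product of $\R$ with the circle bundle of directions of $\xi$. We fix a product metric on it, invariant under rotations of the fibers. The map $z\mapsto-z=(x,\theta+\pi,-p)$ is an isometry which reverses the flow. The derivatives of the right hand sides of \eqref{eq:geo} are bounded. Hence the derivatives of $\varphi_t$ of any fixed order are at most $Ce^{C|t|}$. Given an orbit $z(t)$, we denote by $y(t)\in M\subset\R^N$ its projection.

\begin{lemma}\label{lem:turn}
Let $\ve>0$ be small. When the orbit of $(x,0,1/\ve)$ reaches the angle $\theta\in[-2\pi,2\pi]$, its position is
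\[
x+\ve e_1+O(\ve^2|\theta|),\qquad e_1=\sin\theta\,X_1+(\cos\theta-1)X_2 .
\]
A full turn takes time $2\pi\ve+O(\ve^2)$, and it changes the position and the inverse momentum by
\[
\Theta(x,\ve)=\big(x+\pi\ve^2R(x)+O(\ve^3),\ \ve+O(\ve^4)\big).
\]
These quantities extend analytically to $\ve=0$.
\end{lemma}
\begin{proof}
With $\ve=1/p$ and $\theta$ as independent variable, \eqref{eq:geo} becomes the analytic system
\[
\frac{dx}{d\theta}=\frac{\ve e}{1+\ve\beta},\qquad \frac{d\ve}{d\theta}=-\frac{\ve^3\sigma}{1+\ve\beta},\qquad \frac{dt}{d\theta}=\frac{\ve}{1+\ve\beta}.
\]
We expand in $\ve$ and use that $\sigma$ has mean zero. After a full turn, the coefficient of $\ve^2$ in $x$ is
\[
\int_0^{2\pi}\big(d_xe(e_1)-\beta e\big)\,d\theta=\pi[X_2,X_1]-\pi(a_1X_1+a_2X_2)=\pi R.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:drift}
There is $c_0>0$ such that, along any geodesic and for $|t|\le10c_0(1+|p(0)|)$,
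\[
\frac12\le\frac{1+|p(t)|}{1+|p(0)|}\le2,\qquad |y(t)-y(0)|\ge\frac{c\,|t|}{1+|p(0)|}.
\]
\end{lemma}
\begin{proof}
The first estimate follows from $|\dot p|\le C$. For the second, assume first that $\ve=1/|p(0)|$ is small. After reversing the geodesic and rotating the frame, $p(0)>0$ and $\theta(0)=0$. Write $\theta(t)=2\pi j+\phi$ with $|\phi|\le\pi$. By Lemma~\ref{lem:turn},
\[
y(t)-y(0)=\pi j\ve^2\big(R+O(c_0+\ve)\big)+\ve\big(e_1(\phi)+|\phi|\,O(c_0+\ve)\big).
\]
Since $R$ is transverse to $\xi$, the norm of this vector is at least $c(|j|\ve^2+\ve|\phi|)\ge c\ve|t|$. For the remaining bounded range of $p(0)$, it is enough to decrease $c_0$.
\end{proof}

\subsection{Complexity of a closed geodesic}
Let $\gamma$ be a closed geodesic of length $\ell$. By Lemma~\ref{lem:drift},
\begin{equation}\label{eq:pbound}
10c_0(1+\max|p|)\le\ell .
\end{equation}
Consider a coordinate disc which meets the orbit almost orthogonally. The return map is defined on a ball of radius $e^{-C\ell}$ in this disc, and its derivatives of order at most $20$ are bounded by $e^{C\ell}$. The same holds for its dependence on $s$ when $u$ is replaced by $u+sf$, with $\|f\|_\B\le C$. We also have
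\begin{equation}\label{eq:rev}
\dist(z(s),-z(t))\ge e^{-C\ell}\qquad\text{for all $s,t$}.
\end{equation}
Indeed, $\varphi_{(t-s)/2}$ sends these two points to a pair of opposite covectors.

\begin{defi}
For $t,a\in\R/\ell\Z$, let $d(t,a)$ be the minimum of $1$ and of the distances $\dist(z(s),\pm z(t))$ with $|s-a|\le c_0$. The \emph{recurrence} and the \emph{complexity} of $\gamma$ are
\[
\Phi(\gamma)=\inf_t\int_{|a-t|\ge2c_0}\log\frac1{d(t,a)}\,da,\qquad
K(\gamma)=\int_0^\ell|p|\,dt+\ell\log(2+\ell)+\Phi(\gamma).
\]
\end{defi}
The complexity is finite if and only if $\gamma$ is primitive. By Fatou's lemma it is lower semicontinuous in $(u,\gamma)$, and the infimum is attained.

\subsection{Variation formulas}
By rescaling covectors we can identify the manifolds $S$ of all the metrics $g_u$. Then the change $u\mapsto u+sf$ multiplies $\lambda$ by $e^{sf}$. We use this identification whenever we differentiate in $u$. It differs from the one given by $(x,\theta,p)$ by a diffeomorphism whose derivatives, and those of its inverse, are $O(1+|p|)$. So the bounds $e^{C\ell}$ are not affected. The next lemma holds for any contact form, and we also apply it to $\alpha$.

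\begin{lemma}\label{lem:var}
Consider a closed orbit of $V$ of period $\ell$. Let $\Pi_s$ be the return map of the Reeb flow of $e^{sf}\lambda$, let $\omega=d\lambda$, and for $v\in\ker\lambda$ write $v_t=d\varphi_t(v)$. At $s=0$,
\begin{equation}\label{eq:var1}
\omega(\partial_s\Pi_s,v_\ell)=\int_0^\ell df(v_t)\,dt .
\end{equation}
If $f$ and $df$ vanish on the orbit, then the orbit persists, and its linearized return map $P_s$ satisfies
\begin{equation}\label{eq:var2}
\omega(\partial_sP_sv,v'_\ell)=\int_0^\ell d^2f(v_t,v'_t)\,dt .
\end{equation}
The period of a nondegenerate orbit has derivative $\int_0^\ell f\,dt$.
\end{lemma}
\begin{proof}
Differentiating the equations of the Reeb field gives $\lambda(\partial_sV)=-f$ and $\iota_{\partial_sV}\omega=df-df(V)\lambda$. Formulas \eqref{eq:var1} and \eqref{eq:var2} follow by variation of constants, since $\varphi_t$ preserves $\omega$. The last claim holds because the period is a critical value of $\oint\lambda$.
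\end{proof}

\section{Spirals around closed Reeb orbits}\label{sec:spirals}
In this section we show that the closed geodesics found in \cite{CdV2} are exponentially close to being degenerate. We also recover their existence and their lengths, in the form that we need. Constants may depend on the Reeb orbit.

Let $\Gamma$ be a closed Reeb orbit of period $T$ with $\tau_\Gamma\neq2$. Fix analytic coordinates and an analytic frame on a solid torus around it. For a large integer $k$, put $h=(\pi k)^{-1/2}$ and $\ve=h\varrho$. In the variables $(x,\varrho)$, Lemma~\ref{lem:turn} gives
\[
\Theta=\mathrm{id}+\tfrac1k\big(W+O(h)\big),\qquad W=(\varrho^2R(x),0),
\]
on a fixed complex neighborhood of the circle $Z_\infty=\Gamma\times\{\sqrt T\}$. By Theorem~\ref{thm:nei} there are analytic vector fields $W_k=W+O(h)$ such that
\begin{equation}\label{eq:nei}
\Theta^k=\exp W_k+O(e^{-ck})
\end{equation}
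near $Z_\infty$, together with derivatives. Since $\tau_\Gamma\ne2$, the three equations $\exp(\varrho^2R)(x)=x$ cut out $Z_\infty$ transversally in a small neighborhood $O$ of it.

\begin{defi}
A \emph{$(\Gamma,k)$-spiral} is a closed geodesic given by a fixed point of $\Theta^k$ in $O$.
\end{defi}

\begin{prop}\label{prop:spirals}
For all large $k$ there are $(\Gamma,k)$-spirals, and they are primitive if $\Gamma$ is. There are constants $b_1,b_2$ such that all $(\Gamma,k)$-spirals $\gamma$ satisfy, as $k\to\infty$:
\begin{itemize}
\item[(i)] $\det(\zeta-P_\gamma)\to(\zeta-1)^2(\zeta^2-\tau_\Gamma\zeta+1)$ as polynomials in $\zeta$,
\item[(ii)] $|\det(I-P_\gamma)|\le e^{-ck}$,
\item[(iii)] $\ell^2=4\pi Tk+b_1\sqrt k+b_2+o(1)$.
\end{itemize}
\end{prop}
\begin{proof}
The points of $O$ at which $\Theta^k$ does not change $x$ form a circle $Z_k$, which converges to $Z_\infty$ in $C^1$. Let $l$ be the time needed for $k$ turns, so that $dl=(\Theta^k)^*\lambda-\lambda$. On the section $\theta=0$, the form $\lambda$ is the sum of $p\alpha$ and of a form on $M$. Therefore
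\begin{equation}\label{eq:dl}
dl=(p\circ\Theta^k-p)\,\alpha\qquad\text{along $Z_k$}.
\end{equation}
As $\alpha\ne0$ along $Z_k$, the critical points of $l|_{Z_k}$ are fixed points. This proves existence. A spiral is homotopic to $\Gamma$ in the solid torus, so it is primitive if $\Gamma$ is.

At a fixed point $P_\gamma=d\Theta^k$, which tends to $d\exp W$. This gives (i). The map $\exp W_k$ preserves $W_k$, so \eqref{eq:nei} yields $P_\gamma W_k=W_k+O(e^{-ck})$. This gives (ii).

By \eqref{eq:nei}, the points of the $W_k$-orbit of a fixed point, for times in $[0,2]$, are fixed up to $O(e^{-ck})$. This arc therefore stays within $O(e^{-ck})$ of $Z_k$, and it runs all the way around. By \eqref{eq:dl}, $l$ is constant on $Z_k$ up to $O(e^{-ck})$. So it suffices to compute $l$ at the point of $Z_k$ which lies over a fixed transversal to $\Gamma$.

Add $h$ times the elapsed time as a new variable. The extended map is $\mathrm{id}+\pi h^2((W,2\varrho)+O(h))$, and it is analytic in $h$. Matching Taylor coefficients, we write it as $\exp(\pi h^2\widehat W_h)+O(h^5)$, with $\widehat W_h$ polynomial in $h$. Its $k$-th power is then $\exp\widehat W_h+O(h^3)$. By the implicit function theorem, $hl$ equals a smooth function of $h$ up to $O(h^3)$, and the value of this function at $0$ is $2\sqrt T$. This proves (iii).
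\end{proof}

\begin{lemma}\label{lem:compact}
Assume that all closed Reeb orbits are nondegenerate. Let $\gamma_n$ be closed geodesics with $\ell_n\to\infty$ and $\liminf\max_{\gamma_n}|p|/\ell_n>0$. Up to reversal, a subsequence consists of $(\Gamma,k_n)$-spirals, with $\Gamma$ fixed and $k_n\to\infty$.
\end{lemma}
\begin{proof}
We may assume that $p(0)=\max|p|=1/\ve_n$. While $1/p$ stays comparable to $\ve_n$, the geodesic makes $O(\ell_n/\ve_n)=O(\ve_n^{-2})$ turns. Iterating Lemma~\ref{lem:turn}, with a bounded number of changes of frame, we find for $0\le t\le\ell_n$
\[
1/p(t)=\ve_n(1+O(\ve_n)),\qquad y(t)=\exp(\tfrac12\ve_ntR)(y(0))+O(\ve_n).
\]
Along a subsequence $y(0)$ converges and $\ve_n\ell_n/2\to T$, where $T>0$ by \eqref{eq:pbound}. The limit point lies on a closed Reeb orbit $\Gamma$ of period $T$. The number $k_n$ of turns, in the frame chosen along $\Gamma$, satisfies $\pi k_n\ve_n^2\to T$. Thus $\gamma_n$ gives a fixed point of $\Theta^{k_n}$ which tends to $Z_\infty$.
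\end{proof}

\section{Holomorphic functions vanishing on a closed geodesic}\label{sec:holo}
The purpose of this section is to construct analytic functions which play the role of bump functions. Their cost must be exponential in $K$, with no logarithmic loss.

We fix a primitive closed geodesic $\gamma$ and write $K=K(\gamma)$. Let $v\in\ker\lambda\otimes\C$ be a unit eigenvector of $d\varphi_\ell$ at $z(0)$, with eigenvalue $\mu$ such that $\frac12\le|\mu|\le2$. Let $J(t)\in\C^N$ be the projection of $v_t$ to $M$. Powers of $\mu$ are defined by the principal logarithm.

\begin{prop}\label{prop:holo}
There are holomorphic functions $F,G$, bounded by $1$ on the complex $c$-neighborhood of $[-1,1]^N$, such that for all real $t$
\[
F(y(t))=0,\qquad dF(J(t))=\mu^{t/\ell}G(y(t)),\qquad\text{and}\qquad \int_0^\ell|G(y(t))|^2dt\ge e^{-CK}.
\]
\end{prop}
The proof takes three lemmas.

\subsection{The complexified geodesic}
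For $t=a+ib\in\C/\ell\Z$, and for a small constant $r_0$, we set
\[
\Lambda(t)=\int_0^{|b|}e^{|p(a)|s}ds,\qquad \Omega=\{\Lambda<r_0\}.
\]
Note that $e^{|p(a)b|}=1+|p(a)|\Lambda$.

\begin{lemma}\label{lem:strip}
The curve $y$ extends holomorphically to $\Omega$, and
\[
c\Lambda\le|\im y(t)|\le|y(t)-y(a)|\le C\Lambda,\qquad c\le|y'(t)|\le C(1+|p(a)|\Lambda).
\]
For a suitable constant $C_1$, the function $Y(t)=e^{-C_1\ell}\mu^{-t/\ell}J(t)$ is $\ell$-periodic and holomorphic on $\Omega$, with $|Y|,|Y'|\le1$.
\end{lemma}
\begin{proof}
We solve \eqref{eq:geo} along the vertical line through $a$, and write $p_a=p(a)$. As long as $x$ stays in a fixed complex chart and $|\theta-\theta(a)-ip_ab|\le1$, we have $|e|+|\beta|\le Ce^{|p_ab|}$ and $|\sigma|\le Ce^{2|p_ab|}$. Integration gives, in turn,
\[
|y(t)-y(a)|\le C\Lambda,\qquad |p(t)-p_a|\le Ce^{|p_ab|}\Lambda,\qquad |\theta(t)-\theta(a)-ip_ab|\le C\Lambda .
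\]
Hence the solution exists while $\Lambda<r_0$. Moreover
\[
y'(t)=\cosh(p_ab)\,y'(a)+i\sinh(p_ab)\,\partial_\theta e(z(a))+O(r_0e^{|p_ab|}).
\]
This bounds $|y'|$. Since $\partial_b\im y=\re y'$, it also gives $|\im y|\ge c\Lambda$. The coefficients of the linearized equations are $O(e^{2|p_ab|})$, and their integral along the vertical segment is $O(1+|p_a|)=O(\ell)$. So $|J|+|J'|\le e^{C\ell}$ for $0\le a\le\ell$. Finally, $J(t+\ell)=\mu J(t)$.
\end{proof}
Using $\Lambda$ as the variable on vertical segments, we obtain
\begin{equation}\label{eq:area}
\int_\Omega|y'|^2\le C\int_0^\ell(1+|p|)\,da\le CK .
\end{equation}

\subsection{Choice of a base point}

\begin{lemma}\label{lem:base}
Let $\rho=e^{-C_2K}$, where $C_2$ is any large enough constant. There is a real $t_0$ with the following properties, where $x_0=y(t_0)$ and $\mathbb D=\{|t-t_0|<\rho\}$.
\begin{itemize}
\item[(i)] The component of $Y(t_0)$ orthogonal to $y'(t_0)$ has norm at least $e^{-CK}$.
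\item[(ii)] On $\Omega\setminus\mathbb D$ one has $|x_0-y|\ge c\rho$, and $\displaystyle\int_{\Omega\setminus\mathbb D}\frac{|y'|^2}{|x_0-y|^2}\le CK$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $L=C\ell$, with $C$ large, and let $a_0$ be a time which realizes $\Phi(\gamma)$. Consider the real times $a$ with $|y(a)-y(a_0)|\le2L^{-4}$. By Lemma~\ref{lem:drift}, two of them are either within $CL^{-3}$ or more than $10c_0$ apart. So they are covered by intervals $I_j=[a_j-L^{-2},a_j+L^{-2}]$, $0\le j\le n$, centered at such times, with the $a_j$ more than $10c_0$ apart. In particular $n\le C\ell$. For $j\ge1$ let $d_j$ be the minimum of $1$ and of $\dist(z(I_j),\pm z(a_0))$. Then $d(a_0,a)\le d_j$ for $|a-a_j|\le c_0/2$, whence
\begin{equation}\label{eq:dj}
\sum_{j\ge1}\log(1/d_j)\le C\Phi(\gamma).
\end{equation}

For $x\in\C^N$ within $L^{-3}$ of $y(a_0)$, let $s_j(x)$ be the solution near $a_j$ of $(x-y(s))\cdot y'(a_j)=0$. Put $\mathcal N_j(x)=x-y(s_j(x))$. We consider the functions
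\[
h_0(t)=d\mathcal N_0|_{y(t)}(Y(t)),\qquad h_j(t)=\mathcal N_j(y(t))\quad(j\ge1),
\]
which are holomorphic and bounded on $|t-a_0|\le2L^{-5}$.

By \eqref{eq:geo}, the point $z(t)$ is a smooth function $\mathcal Z$ of the $2$-jet of $y$ at $t$. This function is invariant under increasing reparametrizations, and its derivative is $O(L^C)$. Now $h_j$ is the difference between $y$ and a reparametrization of $y|_{I_j}$. Hence its $2$-jet at $a_0$ has norm at least $L^{-C}d_j$. Similarly, $e^{C_1\ell}\mu^{t/\ell}h_0$ differs from $J$ by a field tangent to $y$. The map $d\mathcal Z$ sends the $2$-jet of $J$ to $v_t$, and that of a tangent field to a multiple of $V$. Since $v_t\in\ker\lambda$ is at distance at least $e^{-C\ell}$ from $\C V$, the $2$-jet of $h_0$ at $a_0$ has norm at least $e^{-C\ell}$.

If $h$ is holomorphic, $|h|\le1$ on $|t|\le2$, and its $2$-jet at $0$ has norm at least $\delta\in(0,1)$, then $\int_{-1}^1\log(1/|h|)\le C\log(2/\delta)$. This follows from Cauchy's inequalities and the Poisson--Jensen formula. We apply it to each $h_j$ after rescaling, and we sum using \eqref{eq:dj}. We obtain a real $t_0$, with $|t_0-a_0|\le L^{-5}$, such that
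\begin{equation}\label{eq:hj}
\sum_{j\ge0}\log^+\frac1{|h_j(t_0)|}\le C\big(\ell\log L+\Phi(\gamma)\big)\le CK .
\end{equation}
The term $j=0$ gives (i).

For real $a$ let $\delta(a)=|x_0-y(a)|$. Then $\delta(a)\ge c|a-t_0|$ on $I_0$. On $I_j$, $j\ge1$, we have $\delta(a)\ge c(|h_j(t_0)|+|a-s_j(x_0)|)$. Elsewhere $\delta\ge L^{-4}$. Since $x_0$ is real, Lemma~\ref{lem:strip} gives $|x_0-y(t)|\ge c(\delta(a)+\Lambda(t))$. If $C_2$ is large, this is at least $c\rho$ outside $\mathbb D$. With $\delta_\rho=\max(\delta,\rho)$, the integral in (ii) is therefore at most
\[
C\int_0^\ell\!\!\int_0^{r_0}\frac{1+|p(a)|\Lambda}{(\delta_\rho(a)+\Lambda)^2}\,d\Lambda\,da\le C\int_0^\ell\Big(\frac1{\delta_\rho}+|p|\log\frac C\delta\Big)da .
\]
By \eqref{eq:hj}, the integral of $1/\delta_\rho$ over $\bigcup I_j$ is at most $CK$. For the remaining terms, cover $\R/\ell\Z$ with bounded overlap by intervals $I$ of length comparable to $c_0(1+|p|)$. If $a_I$ minimizes $\delta$ on $I$, Lemma~\ref{lem:drift} gives $2\delta(a)\ge|y(a)-y(a_I)|\ge c|a-a_I|/|I|$. Hence
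\[
\int_I\frac{da}{\max(\delta,L^{-4})}\le C|I|\log L,\qquad \int_I|p|\log\frac C\delta\,da\le C\int_I(1+|p|)\,da .
\]
Summing over $I$ proves (ii).
\end{proof}

\subsection{A plurisubharmonic weight}
For a small constant $r_1$, consider the convex domain
\[
\mathcal O=\{X=(x,w)\in\C^N\times\C\,:\,\re x\in(-2,2)^N,\ |\im x|<r_1,\ |w|<r_1\}.
\]
Let $\chi_0\colon\R^N\to[0,1]$ be smooth, equal to $1$ on the ball of radius $3r_1$, and supported in the ball of radius $4r_1$. By Lemma~\ref{lem:strip}, $\chi(t)=\chi_0(\im y(t))$ has compact support in $\Omega$ if $r_1$ is small. We define
\[
\Psi(X,t)=x-y(t)-wY(t),\qquad U(X)=\frac1{2\pi}\int_\Omega\chi(t)\,\big|\nabla_t\log|\Psi(X,t)|\big|^2 .
\]

\begin{lemma}\label{lem:psh}
The function $CK|X|^2-U(X)$ is plurisubharmonic on $\mathcal O$.
\end{lemma}
\begin{proof}
For $0<\delta<1$, the function $\phi=\frac12\log(|\Psi|^2+\delta^2)$ is smooth and plurisubharmonic on $\mathcal O\times\Omega$. Let $U_\delta$ be defined as $U$, with $\phi$ in place of $\log|\Psi|$. Integration by parts gives
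\[
-2\pi U_\delta=\int_\Omega\chi\,\phi\,\Delta_t\phi-\frac12\int_\Omega\phi^2\Delta_t\chi .
\]
Up to a positive factor, the first term is the integral of the form $\chi\phi\,dd^c\phi$ along the fibers of $\mathcal O\times\Omega\to\mathcal O$. Its $dd^c$ is the fiber integral of $dd^c(\chi\phi)\wedge dd^c\phi$. This form is the sum of the positive form $\chi(dd^c\phi)^2$ and of terms containing derivatives of $\chi$.

On the support of $d\chi$ we have $|\Psi|\ge r_1$. There $\chi$ and $\phi$ are smooth functions of $(X,y(t),Y(t))$, with derivatives bounded uniformly in $\delta$. Each integrand in which $\chi$ is differentiated contains one $\partial_t$ and one $\partial_{\bar t}$. So it is $O(|y'|^2+|Y'|^2)=O(|y'|^2)$, and the same holds after differentiating in $X$. By \eqref{eq:area}, $CK|X|^2-U_\delta$ is plurisubharmonic. Finally $|\nabla_t\phi|=|\langle\partial_t\Psi,\Psi\rangle|/(|\Psi|^2+\delta^2)$, so $-U_\delta$ decreases to $-U$ as $\delta\to0$.
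\end{proof}

\subsection{Proof of Proposition~\ref{prop:holo}}
Let $B$ be the ball of radius $\rho^2$ around $X_0=(x_0,0)$. For $X\in B$, let $s(X)=t_0+O(\rho^2)$ solve $\Psi(X,s)\cdot y'(t_0)=0$, and put $H(X)=\Psi(X,s(X))$. Then $H$ is a holomorphic map to $y'(t_0)^\perp\simeq\C^{N-1}$, and $\partial_xH$ is close to the orthogonal projection. By Lemma~\ref{lem:base}(i), some component $H_1$ of $H$ satisfies $|\partial_wH_1(X_0)|\ge e^{-CK}$.

We estimate $U$ on $B$. Outside $\mathbb D$ we have $|\Psi|\ge\frac12|x_0-y|$, so this region contributes at most $CK$, by Lemma~\ref{lem:base}(ii). On $\mathbb D$ we have $\chi=1$ and $\partial_t\Psi=-y'(t_0)+O(\sqrt\rho)$. Hence, with $s=s(X)$,
\[
\big|\nabla_t\log|\Psi|\big|=\big(1+O(\sqrt\rho)\big)\frac{|y'(t_0)|^2|t-s|}{|H|^2+|y'(t_0)|^2|t-s|^2}\qquad\text{for }|t-s|\ge|H|,
\]
while the gradient is $O(1/|H|)$ for $|t-s|\le|H|$. Integrating, and taking $C_2$ large, we get
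\begin{equation}\label{eq:U}
\Big|U-\log\frac1{|H|}\Big|\le\frac1{4N}\log\frac1{|H|}+CK\qquad\text{on $B\setminus\{H=0\}$}.
\end{equation}

Consider the plurisubharmonic weight
\[
\psi=(2N-1)(CK|X|^2-U)+2(N+2)\log|X-X_0|,
\]
which is at most $CK$ on $\mathcal O$. Both numbers $(2N-1)(1\pm\frac1{4N})$ lie in $(2N-2,2N)$. So, by \eqref{eq:U}, $e^{-\psi}$ is not integrable near any zero of $H$, whereas $|H|^2e^{-\psi}$ is integrable away from $X_0$. More precisely, let $\chi_1$ be a standard cutoff supported in $B$ and equal to $1$ on the ball of half the radius. Then $\int|H_1\bar\partial\chi_1|^2e^{-\psi}\le e^{CK}$. Theorem~\ref{thm:hor} gives a function $F_1$ with
\[
\bar\partial F_1=H_1\bar\partial\chi_1,\qquad \int_{\mathcal O}|F_1|^2e^{-\psi}\le e^{CK}.
\]
Near $X_0$ the function $F_1$ is holomorphic. Since the integral is finite, $F_1$ vanishes there on $\{H=0\}$, and $dF_1(X_0)=0$.

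Thus $\widetilde F=\chi_1H_1-F_1$ is holomorphic on $\mathcal O$, its $L^2$ norm is at most $e^{CK}$, and $|\partial_w\widetilde F(X_0)|\ge e^{-CK}$. The identity
\[
\widetilde F(y(t)+wY(t),w)=0
\]
holds near $(t_0,0)$, hence for all real $t$ and $|w|<r_1$. We evaluate it, and its $w$-derivative, at $w=0$. The two identities of the proposition follow for
\[
F=e^{-CK}\widetilde F(\cdot,0),\qquad G=-e^{-CK+C_1\ell}\,\partial_w\widetilde F(\cdot,0).
\]
For $C$ large these functions are bounded by $1$ near the cube, by Cauchy's inequalities. Finally $|G(x_0)|\ge e^{-C'K}$ and $G\circ y$ is $C$-Lipschitz, which gives the lower bound on the integral.\qed

\section{Generic metrics}\label{sec:generic}
In this section we define the class $\G$ and prove part (i) of Theorem~\ref{thm:main}. For a constant $c_1>0$ and an integer $A$, consider the following property of a metric.
\begin{itemize}
\item[$(\mathrm N_A)$] If $\gamma$ is a closed geodesic with $K(\gamma)\le c_1A$, and $\zeta$ is a root of unity of order at most $A^3$, then $|\det(P_\gamma-\zeta)|>e^{-A}$.
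\end{itemize}

\begin{defi}
The class $\G$ consists of the metrics $g_u$, for all choices of $(M,\xi,g_0)$ and of the auxiliary data above, which satisfy the following conditions.
\begin{itemize}
\item[(G1)] Closed Reeb orbits are nondegenerate, and distinct ones have distinct traces. Distinct primitive ones have incommensurable periods.
\item[(G2)] Closed geodesics are nondegenerate. Primitive ones which are distinct up to reversal have incommensurable lengths.
\item[(G3)] For some $c_1>0$ there are infinitely many integers $n$ such that $(\mathrm N_A)$ holds for all integers $A\in[n,n^{10}]$.
\end{itemize}
\end{defi}

For $k\in\mathbb N^N$ let $\mathrm{Ch}_k$ be the product of the Chebyshev polynomials of degrees $k_i$ in the variables $x_i$. Put $f_k=e^{-C_0|k|}\mathrm{Ch}_k$, with $C_0$ so large that $\sum\|f_k\|_\B<\infty$. Given $u_0\in\B$, let $\mathbb P$ be the law of
\[
u=u_0+\sum_ks_kf_k,
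\]
where the $s_k$ are independent and uniform in $[-1,1]$. A Borel set which has full $\mathbb P$-measure for every $u_0$ is prevalent, and in particular dense.

\subsection{Quantitative nondegeneracy}

\begin{lemma}\label{lem:sard}
Let $0<\eta<\frac12$, and let $Z\subset\R^8_\upsilon\times\R_s$ have diameter at most $1/\eta$. Let $Q$ be a real function on the $\eta$-neighborhood of $Z$, with $C^{17}$ norm at most $1/\eta$. Assume that
\[
|Q|+|\partial_\upsilon Q|\le\delta,\qquad|\partial_sQ|\ge\eta\qquad\text{on $Z$}.
\]
Then the projection of $Z$ to the $s$-axis has outer measure at most $\eta^{-C}\sqrt\delta$, with $C$ absolute.
\end{lemma}
\begin{proof}
We may assume $\delta\le c\eta^{10}$. Cover $Z$ by $\eta^{-C}$ balls of radius $c\eta^5$ centered on it. Near each of them the set $\{Q=0\}$ is a graph $s=\phi(\upsilon)$, with $\|\phi\|_{C^{16}}\le\eta^{-C}$. The points of $Z$ in the ball satisfy $|s-\phi(\upsilon)|+|d\phi(\upsilon)|\le\eta^{-C}\delta$. Theorem~\ref{thm:yom}, applied after rescaling, concludes the proof.
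\end{proof}

\begin{prop}\label{prop:nd}
Given a closed ball in $\B$, there is $c_1>0$ such that the set $E_A$ of those $u$ in the ball for which $(\mathrm N_A)$ fails is closed, and $\mathbb P(E_A)\le e^{-cA}$ for large $A$.
\end{prop}
\begin{proof}
Closedness follows from \eqref{eq:pbound} and the semicontinuity of $K$. Let $\eta=e^{-\kappa A}$, where $\kappa>0$ is small. We take $c_1$ so small, depending on $\kappa$, that all the bounds $e^{C\ell}$ and $e^{CK}$ of Sections~\ref{sec:prelim} and~\ref{sec:holo} are at most $1/\eta$ when $K\le c_1A$. Below, $C$ does not depend on $\kappa$.

Fix a family of $\eta^{-C}$ coordinate discs in $S$, whose centers and normal directions are $\eta^{100}$-dense in the region of momentum $O(A)$. Let $u\in E_A$, with corresponding $\gamma$ and $\zeta$. Choose a disc of the family which $\gamma$ meets within $C\eta^{100}$ of its center, almost orthogonally, and start $\gamma$ there. Let $\Pi$ be the return map and $P=d\Pi$. Then $P$ has an eigenvalue $\mu$ with $|\mu-\zeta|\le e^{-A/4}$. Let $v,J,F,G$ be as in Proposition~\ref{prop:holo}. We identify $\ker\lambda$ with the tangent space of the disc by projecting along $V$.

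\smallskip\noindent\emph{The case $\zeta=1$.} Let $\nu(f)=\omega(\partial_s\Pi_{u+sf},Pv)$ at $s=0$, extended linearly to complex $f$. By \eqref{eq:var1},
\[
|\nu(F\overline G)|=\Big|\int_0^\ell\mu^{t/\ell}|G(y(t))|^2dt\Big|\ge\frac\eta2,\qquad |\nu(f)|\le\eta^{-C}\|f\|_{C^3}.
\]
The function $F\overline G$ on the cube has a bounded holomorphic extension to a fixed neighborhood. So its Chebyshev coefficients are $O(e^{-c|k|})$, and the terms with $|k|>C\log(1/\eta)$ contribute at most $\eta/4$ to $\nu(F\overline G)$. Therefore
\begin{equation}\label{eq:k}
|\nu(f_k)|\ge\eta^C\qquad\text{for some $k$ with }|k|\le C\log(1/\eta).
\end{equation}

We split the event according to the disc, the index $k$, and two intervals of length $\eta^{100}$ which contain $\ell$ and $s=s_k$. This gives $\eta^{-C}$ pieces. In one piece, fix all the coordinates other than $s$. The geodesics concerned are then fixed points of a single family of return maps $\Pi_s$, with derivatives at most $1/\eta$. Consider
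\[
Q(z,w,s)=w\cdot(\Pi_s(z)-z),\qquad z,w\in\R^4 .
\]
Let $z$ be the fixed point, and let $w$ be the real or the imaginary part of $\omega(\cdot,Pv)$. Then $Q=0$ and $\partial_wQ=0$. Since $\omega((P-I)\,\cdot\,,Pv)=(1-\mu)\,\omega(\cdot,v)$, we have $|\partial_zQ|\le\eta^{-C}e^{-A/4}$. By \eqref{eq:k}, $|\partial_sQ|\ge\eta^C$ for one of the two choices of $w$. By Lemma~\ref{lem:sard} and Fubini's theorem, the total probability is at most $\eta^{-C}e^{-A/8}$. This is at most $e^{-A/16}$ if $\kappa$ is small.

\smallskip\noindent\emph{The case $\zeta\ne1$.} We apply the first case with $\lfloor\kappa A\rfloor$ in place of $A$, after decreasing $c_1$. Discarding an event of probability $e^{-cA}$, we may assume $|\det(P-I)|\ge\eta$. The fixed point is then locally unique and depends smoothly on the metric, with derivatives at most $\eta^{-C}$. Let $P_u$ and $\omega_u$ be the linearized return map and the symplectic form at this point, and put
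\[
Q_u(v')=\re\big(\bar\zeta\,\omega_u(P_uv',\overline{v'})\big),\qquad v'\in\C^4 .
\]
The derivative of $Q_u$ at $v$, in the direction $v'$, is
\[
\re\big(\bar\zeta\bar\mu^{-1}\omega(v',\bar v)+\bar\zeta\mu\,\omega(v,\overline{v'})\big).
\]
As $\omega(v',\bar v)+\omega(v,\overline{v'})$ is purely imaginary, both $dQ_u$ and $Q_u$ are $O(\eta^{-C}e^{-A/4})$ at $v$.

Now let $\nu(f)=\partial_sQ_{u+sf}(v)$ at $s=0$, so that again $|\nu(f)|\le\eta^{-C}\|f\|_{C^3}$. The function $|F|^2$ vanishes to second order along $\gamma$. So it changes neither the fixed point nor the symplectic form at that point. By \eqref{eq:var2},
\[
\nu(|F|^2)=\re(\bar\zeta/\bar\mu)\int_0^\ell\big(|dF(J)|^2+|dF(\bar J)|^2\big)dt\ge c\eta .
\]
Hence \eqref{eq:k} holds again. We split the event as before, and also according to $\zeta$, which takes at most $A^6$ values. Lemma~\ref{lem:sard}, applied to $Q$ as a function of $(v',s_k)$, gives the bound $A^6\eta^{-C}e^{-A/8}$. For small $\kappa$ this concludes the proof.
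\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}
It is enough to work in a ball of $\B$. By Proposition~\ref{prop:nd}, condition (G3), with the constant $c_1$ found there, defines a $G_\delta$ set. By the Borel--Cantelli lemma its complement in the ball is $\mathbb P$-null, so it is generic. If an iterate of a primitive closed geodesic is degenerate, then $(\mathrm N_A)$ fails for all large $A$. Thus (G3) implies the first half of (G2).

The other conditions follow from ordinary transversality. By Lemma~\ref{lem:var}, the following maps are submersions when $u$ varies in $C^\infty(M)$.
\begin{itemize}
\item The map $(z,u)\mapsto\Pi_u(z)-z$, at a primitive closed Reeb orbit. Indeed, the orbit is embedded, so $df|_\xi$ can be prescribed along it.
\item The map to $SL_2(\R)$, or to $SL_2(\R)^2$, given by the linearized return maps of one, or of two distinct, primitive nondegenerate Reeb orbits. Indeed, the transverse Hessian of $f$ can be prescribed.
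\item The pair of periods of two such orbits, and the pair of lengths of two primitive nondegenerate closed geodesics which are distinct up to reversal. Indeed, the two curves have different images, because $z$ is determined by the $2$-jet of $y$.
\end{itemize}
The span of the $f_k$ is dense in $C^\infty(M)$. So, locally, each map remains a submersion when only finitely many suitable $s_k$ vary. By the theorems of Sard and Fubini, the existence of a degenerate primitive Reeb orbit is locally a closed $\mathbb P$-null condition. By Fubini's theorem, the same holds for each of the equations
\[
\operatorname{tr}P^j=2,\qquad \operatorname{tr}P^j=\operatorname{tr}P'^{j'},\qquad jT=j'T',\qquad j\ell=j'\ell'
\]
on the remaining maps. Since $\B$ is separable, countably many such local conditions cover all the exceptions. Each defines a locally closed set with empty interior, so their union is meager and $\mathbb P$-null. Finally, if all iterates of a Reeb orbit are nondegenerate, then their traces are distinct.\qed

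\section{Characterization of the spirals}\label{sec:char}
Throughout the section $g\in\G$, and $n$ runs over an infinite set of integers provided by (G3). The goal is the following converse of Proposition~\ref{prop:spirals}.

\begin{theorem}\label{thm:char}
Let $\gamma_n$ be primitive closed geodesics of lengths $\ell_n\in[n^3,n^3+1]$. Assume that, for some $c_2>0$ and $\tau\ne2$,
\[
|\det(I-P_{\gamma_n})|\le e^{-c_2\ell_n^2},\qquad \det(\zeta-P_{\gamma_n})\to(\zeta-1)^2(\zeta^2-\tau\zeta+1).
\]
Then, up to reversal, a subsequence consists of $(\Gamma,k_n)$-spirals, where $\tau_\Gamma=\tau$.
\end{theorem}

We drop the index $n$ and assume that it is large. Property $(\mathrm N_A)$ holds for $\frac12\sqrt\ell\le A\le\ell^3$. We will show that $\max|p|=o(\ell)$ implies $K(\gamma)=o(\ell^2)$, which contradicts this property. The work lies in bounding the recurrence.

\subsection{Close returns}
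The first lemma says that a periodic orbit of small diameter forces a resonance.

\begin{lemma}\label{lem:fourier}
Let $(z_i)_{i\in\Z/q}$ be a periodic orbit of a map $\Pi$, of exact period $q\ge2$ and of diameter $\rho$. Assume $\|d^2\Pi\|\le L$ on its convex hull, and let $P_0=d\Pi(z_0)$. For each $j\ne0$ there are a $q$-th root of unity $\zeta_j$, with $\zeta_j^j\ne1$, and a unit vector $v$ such that $|(P_0-\zeta_j)v|\le qL\rho$. Moreover, if $\zeta_1^j\ne1$, then $\max_i|z_{i+j}-z_i|\ge\rho/q^3$.
\end{lemma}
\begin{proof}
The differences $w_i=z_{i+j}-z_i$ satisfy $|w_{i+1}-P_0w_i|\le L\rho|w_i|$. For $\zeta^q=1$ put $\hat w(\zeta)=\frac1q\sum_i\zeta^{-i}w_i$, so that $\hat w(\zeta)=(\zeta^j-1)\hat z(\zeta)$. Let $\zeta_j$ maximize $|\hat w|$. Then $|\hat w(\zeta_j)|\ge\max|w_i|/q>0$, while $|(P_0-\zeta_j)\hat w(\zeta_j)|\le L\rho\max|w_i|$. This proves the first claim. For $j=1$ it also gives $|\hat z(\zeta_1)|\ge\rho/(2q^2)$. The second claim follows, since $|\zeta_1^j-1|\ge4/q$.
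\end{proof}

\begin{lemma}\label{lem:few}
There is a time $t$ such that the set $\{a:d(t,a)\le e^{-\sqrt\ell}\}$ has measure $o(\ell)$.
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, this measure is at least $\epsilon\ell$ for all $t$, with $\epsilon>0$ fixed. In this proof constants may depend on $\epsilon$ and $g$. For each $t$ there are at least $c\ell$ times, at mutual distance at least $c_0$, at which $z$ is within $e^{-\sqrt\ell}$ of $\pm z(t)$. Two of them have the same sign and differ by some $a\in[c_0,C]$. Hence
\[
\dist(\varphi_a(z(t)),z(t))\le Ce^{-\sqrt\ell}.
\]
By Lemma~\ref{lem:drift} and \eqref{eq:pbound}, this forces $|p(t)|\le C$. By (G2) there are finitely many closed orbits of bounded period, and they are nondegenerate. So $z(t)$ lies within $Ce^{-\sqrt\ell}$ of one of them. By connectedness this orbit does not depend on $t$. Along a subsequence it is a fixed primitive orbit $\gamma_*$.

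Thus $\gamma$ is a periodic orbit of the return map of $\gamma_*$, of exact period $2\le q\le C\ell$ and of diameter at most $Ce^{-\sqrt\ell}$. Lemma~\ref{lem:fourier} gives a $q$-th root of unity $\zeta$ with $|\det(P_{\gamma_*}-\zeta)|\le C\ell e^{-\sqrt\ell}$. This contradicts $(\mathrm N_A)$ for $A=\lceil\frac12\sqrt\ell\rceil$.
\end{proof}

From now on $B$ is a large constant, and the constants $C$ do not depend on it.

\begin{lemma}\label{lem:group}
There is an integer $q\ge1$, with $m=\ell/q\ge10c_0$, such that for all $s$
\begin{align*}
\dist(z(s+a),z(s))&\le e^{-(B-1)\ell}&&\text{if }a\in m\Z,\\
\dist(z(s+a),z(s))&\ge e^{-(B+C)\ell}&&\text{if }\dist(a,m\Z)\ge c_0/2 .
\end{align*}
\end{lemma}
\begin{proof}
The function $\delta(a)=\max_s\dist(z(s+a),z(s))$ is even and subadditive on $\R/\ell\Z$. It satisfies $\delta(a)\le C\ell|a|$, and $\delta(a)\ge c|a|/\ell$ for $|a|\le10c_0$, by Lemma~\ref{lem:drift}. Consider the subgroup generated by the elements of order at most $\ell/c_0$ with $\delta\le e^{-B\ell}$. There are at most $C\ell^2$ generators, so $\delta\le C\ell^3e^{-B\ell}$ on this subgroup. Hence it misses $[5c_0,10c_0]$, and therefore $(0,10c_0]$. We write it as $m\Z/\ell\Z$, and the first estimate follows.

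Suppose $\delta(a)\le e^{-(B+1)\ell}$. By the pigeonhole principle, some $1\le j\le\ell/c_0$ satisfies $|ja|\le2c_0$ in $\R/\ell\Z$. Then $|ja|\le C\ell\,\delta(ja)\le C\ell^2\delta(a)$. So $a$ is within $C\ell^2\delta(a)$ of an element $a'$ with $ja'=0$, and $\delta(a')\le C\ell^3\delta(a)\le e^{-B\ell}$. Thus $a'\in m\Z$. The second estimate follows, because $\delta(a)\le e^{C\ell}\dist(z(s+a),z(s))$ for every $s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:char}}
By Lemma~\ref{lem:compact} and Proposition~\ref{prop:spirals}(i), it is enough to rule out $\max|p|=o(\ell)$. Assume this. We claim that
\begin{equation}\label{eq:goal}
\Phi(\gamma)=o(\ell^2).
\end{equation}
Then $K(\gamma)=o(\ell^2)$, which contradicts $(\mathrm N_A)$ for $A=\lfloor c_2\ell^2\rfloor$ and $\zeta=1$.

Take $t$ from Lemma~\ref{lem:few}, and $q,m$ from Lemma~\ref{lem:group}. The set in Lemma~\ref{lem:few} has measure at least $c_0q$, so $q=o(\ell)$. The two lemmas and \eqref{eq:rev} also give
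\begin{equation}\label{eq:far}
\Phi_0:=\int_{\dist(a-t,m\Z)\ge3c_0/2}\log\frac1{d(t,a)}\,da\le(B+C)\ell\cdot o(\ell)+\ell^{3/2}=o(\ell^2).
\end{equation}
If $q=1$, this proves \eqref{eq:goal}. So let $q\ge2$.

\smallskip\noindent\emph{Step 1: the closest returns have comparable distances.} Take the disc through $z_0=z(t)$ orthogonal to $V$. The orbit crosses it at times exponentially close to $t+jm$, at points $z_j$. They form an orbit of exact period $q$ of the return map $\Pi$ with return time close to $m$. Its diameter satisfies $0<\rho\le Ce^{-(B-1)\ell}$. Since $\Pi$ preserves $\omega$, we can change $P_0=d\Pi(z_0)$ by $O(e^{C\ell}\rho)$ so that it becomes symplectic for $\omega(z_0)$. We have $\|P_0\|\le e^{Cm}$, hence
\[
P_0^q=P_\gamma+O(e^{C\ell}\rho).
\]

Let $\mu_1^{\pm1},\mu_2^{\pm1}$ be the eigenvalues of $P_0$. By Lemma~\ref{lem:fourier}, $|\det(P_0-\zeta_j)|\le e^{C\ell}\rho$. So, for $B$ large, each $\zeta_j$ is within $e^{-\ell}$ of an eigenvalue. Say that $\zeta:=\zeta_1\neq1$ is close to $\mu_1$. Then $\mu_1^q\to1$, and the hypothesis gives $\mu_2^q+\mu_2^{-q}\to\tau\ne2$. It follows that $\mu_2^{\pm1}$ are at distance at least $c/q$ from all $q$-th roots of unity, where $c$ depends on $\tau$.

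This has two consequences. First, all the eigenvalues are at distance at least $c/q$ from $1$, so that
\begin{equation}\label{eq:root}
\|(P_0-I)^{-1}\|\le e^{C\ell},\qquad |\det(P_0-\zeta)|\le e^{C\ell}\rho .
\end{equation}
Second, $\zeta_j\in\{\zeta,\bar\zeta\}$, and so $\zeta^j\ne1$, for every $j\ne0$ in $\Z/q$. The last claim of Lemma~\ref{lem:fourier} then gives $|z_j-z_0|\ge e^{-C\ell}\rho$. By Lemma~\ref{lem:drift} and \eqref{eq:rev}, it follows that $d(t,a)\ge e^{-C\ell}\rho$ for $|a-t-jm|\le3c_0/2$. Therefore
\[
\Phi(\gamma)\le\Phi_0+Cq\big(\ell+\log(1/\rho)\big).
\]
It remains to show that $q\log(1/\rho)=o(\ell^2)$. This is clear if $\rho\ge e^{-3B\ell}$, so we assume the opposite.

\smallskip\noindent\emph{Step 2: a shorter resonant geodesic.} By \eqref{eq:root} and the contraction principle, $\Pi$ has a fixed point within $e^{C\ell}\rho$ of $z_0$. It gives a closed geodesic $\gamma_*$ of length $m_*=m+O(e^{C\ell}\rho)$, which follows $\gamma$ within $e^{-2B\ell}$ for $q$ periods. For $B$ large, this error is less than half of the lower bounds in Lemma~\ref{lem:group} and in \eqref{eq:rev}. So, during these $q$ periods, the function $d_*$ of $\gamma_*$ satisfies $d_*(t,a)\ge\frac12d(t,a)$ whenever $\dist(a-t,m_*\Z)\ge2c_0$. Integrating, we get $q\,\Phi(\gamma_*)\le\Phi_0+C\ell$. By \eqref{eq:far} and $\max|p|=o(\ell)$,
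\[
qK(\gamma_*)=o(\ell^2).
\]
We apply $(\mathrm N_A)$ to $\gamma_*$ and $\zeta$, with $A=\lceil\ell+K(\gamma_*)/c_1\rceil$. Together with \eqref{eq:root}, it gives
\[
e^{-A}<|\det(P_{\gamma_*}-\zeta)|\le e^{C\ell}\rho .
\]
Hence $q\log(1/\rho)\le q(A+C\ell)=o(\ell^2)$. This proves \eqref{eq:goal}.\qed

\section{The wave trace and the Reeb periods}\label{sec:trace}
In this section we prove Theorem~\ref{thm:formula}, part (ii) of Theorem~\ref{thm:main} and Proposition~\ref{prop:example}.

\subsection{Generic case}
Let $g\in\G$. By (G2) and \eqref{eq:pbound}, the set of lengths is discrete, and each length belongs to exactly one closed geodesic and to its reverse. The kernel of the wave equation is real and symmetric, so these two geodesics contribute equally to the wave trace. By Theorem~\ref{thm:mel}, the spectrum determines the set of lengths and the function $\D$. It therefore determines the detected pairs. The primitive lengths are those of the primitive geodesics. If $\gamma$ has length $\ell$ and $\chi(\zeta)=\det(\zeta-P_\gamma)$, then
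\begin{equation}\label{eq:iter}
\D(\ell)=|\chi(1)|,\qquad \frac{\D(2\ell)}{\D(\ell)}=|\chi(-1)|,\qquad \frac{\D(3\ell)}{\D(\ell)}=|\chi(e^{2\pi i/3})|^2 .
\end{equation}
For $\chi=(\zeta-1)^2(\zeta^2-\tau\zeta+1)$, the last two expressions equal $4|\tau+2|$ and $9(\tau+1)^2$.

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
If $\Gamma$ is primitive, then $(T_\Gamma,\tau_\Gamma)$ is detected, by Proposition~\ref{prop:spirals} and \eqref{eq:iter}.

Conversely, let $(T,\tau)$ be detected by the lengths $\ell_k$, and let $\chi_k$ be the corresponding characteristic polynomials. They are real, monic and reciprocal of degree four. They are bounded at $\pm1$, so their coefficients are bounded. Any limit vanishes at $1$, and hence has the form $(\zeta-1)^2(\zeta^2-\tau'\zeta+1)$. By \eqref{eq:iter}, $|\tau'+2|=|\tau+2|$ and $|\tau'+1|=|\tau+1|$. Thus $\tau'=\tau$. Also $\ell_k^2\sim4\pi Tk$, so $\D(\ell_k)\le e^{-c_2\ell_k^2}$ for some $c_2>0$ and all large $k$.

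Since $\ell_{k+1}-\ell_k\to0$, for each large $n$ given by (G3) we can choose $k$ with $\ell_k,\ell_{k+1}\in[n^3,n^3+1]$. We apply Theorem~\ref{thm:char} twice. Along a subsequence, $\ell_k$ and $\ell_{k+1}$ are the lengths of a $(\Gamma,k')$-spiral and of a $(\Gamma',k'')$-spiral, with $\tau_\Gamma=\tau_{\Gamma'}=\tau$. By (G1), $\Gamma=\Gamma'$. Proposition~\ref{prop:spirals}(iii) gives
\[
4\pi T+o(1)=(k''-k')\big(4\pi T_\Gamma+o(1)\big).
\]
Hence $(T,\tau)=(jT_\Gamma,\tau_\Gamma)$ for some integer $j\ge1$.

If $j\ge2$, or if $\Gamma$ is not primitive, then $T$ is a proper multiple of a primitive period, which is the first entry of a detected pair. Otherwise $(T,\tau)\in\mathcal R(g)$. Finally, the first entry of a detected pair is always a multiple of a primitive period. By (G1), no primitive period is a proper multiple of such a number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
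By Theorem~\ref{thm:formula}, $\mathcal R(g)=\mathcal R(g')$. By (G1), a primitive closed Reeb orbit is determined by its period, which gives the bijection. The multipliers are the roots of $\zeta^2-\tau_\Gamma\zeta+1$.
\end{proof}

\subsection{An exceptional pair}
The example comes from a linear relation between heat traces, in the spirit of \cite{DR}.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $a/T$ be a positive integer. Let $N(a,T)$ be the circle bundle with fibers of length $T$ over the square flat torus of area $a$, with a connection form $\alpha$ whose curvature is the area form. We lift the flat metric to $\ker\alpha$. The Reeb orbits are the fibers. On the Fourier mode $k\ne0$ along the fibers, the sub-Laplacian has the Landau levels $2\pi|k|(2l+1)/T$, $l\ge0$, each of multiplicity $|k|a/T$. With $\vartheta(q)=\sum_{n\in\Z}q^{n^2}$, the heat trace is
\begin{equation}\label{eq:heat}
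Z_{N(a,T)}(t)=\vartheta(e^{-4\pi^2t/a})^2+\frac{2a}T\sum_{k\ge1,\,l\ge0}k\,e^{-2\pi k(2l+1)t/T}.
\end{equation}

Realize $N_0=N(1,\frac12)$ as the quotient of the Heisenberg group, with $\alpha=dz+\frac12(x\,dy-y\,dx)$, by the lattice $\Z^2\times\frac12\Z$. The isometric involution $\iota(x,y,z)=(-x,-y,z+\frac14)$ preserves four fibers and shifts each of them by $\frac14$. So it acts freely, and $N_1=N_0/\iota$ has Reeb orbits of period $\frac14$.

By the holomorphic Lefschetz formula, the trace of $\iota$ on the lowest level of the mode $k$ is $2(-1)^k$. The raising operator anticommutes with $\iota$, so the trace on the level $l$ is $2(-1)^{k+l}$. In the mode $k=0$ only the constants contribute. With $q=e^{-4\pi t}$, Jacobi's two-square theorem gives
\[
2Z_{N_1}-Z_{N_0}=1+4\sum_{k\ge1,\,l\ge0}(-1)^{k+l}q^{k(2l+1)}=\vartheta(-q)^2=2\vartheta(q^2)^2-\vartheta(q)^2 .
\]
By \eqref{eq:heat}, the right hand side equals $2Z_{N_2}-Z_{N_3}$, where $N_2=N(\frac\pi2,\frac\pi2)$ and $N_3=N(\pi,\frac\pi2)$. Hence
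\[
N_1\sqcup N_1\sqcup N_3\qquad\text{and}\qquad N_0\sqcup N_2\sqcup N_2
\]
are isospectral. The first has the period $\frac14$. The periods of the second are the multiples of $\frac12$ and of $\frac\pi2$.
\end{proof}

\appendix
\section{Quoted results}\label{app}
We state the four theorems used above, in the form in which we apply them. The first extends the formula of Duistermaat and Guillemin \cite{DG}, and it holds for any smooth volume on $M$.

\begin{theorem}[\cite{Mel,CdV3}]\label{thm:mel}
On a closed contact sub-Riemannian three-manifold, the distribution $\sum_je^{it\sqrt{\lambda_j}}$ is smooth for $t>0$ outside the set of lengths of closed geodesics. If all the closed geodesics of length $\ell$ are nondegenerate, then its leading singularity at $\ell$ is, up to a nonzero universal constant,
\[
\sum_\gamma\frac{\ell_\gamma^{\#}\,i^{m_\gamma}}{|\det(I-P_\gamma)|^{1/2}}\,(t-\ell+i0)^{-1}.
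\]
Here $\gamma$ runs over these geodesics, $\ell^\#_\gamma$ is the primitive length and $m_\gamma$ is a Maslov index.
\end{theorem}

\begin{theorem}[\cite{Nei,GV}]\label{thm:nei}
Let $f$ be real-analytic, with $|f-\mathrm{id}|\le\epsilon$ on the complex $\delta$-neighborhood of a real domain, where $\delta$ is fixed and $\epsilon$ is small. On the $\delta/2$-neighborhood there is a real-analytic vector field $W=f-\mathrm{id}+O(\epsilon^2)$ such that $f=\exp W+O(e^{-c/\epsilon})$.
\end{theorem}

\begin{theorem}[{\cite[Thm.\,4.4.2]{Hor}}]\label{thm:hor}
Let $\mathcal O$ be a bounded pseudoconvex domain and let $\psi$ be plurisubharmonic on it. If a $\bar\partial$-closed $(0,1)$-form $h$ satisfies $\int|h|^2e^{-\psi}<\infty$, then $h=\bar\partial f$ for some $f$ with $\int|f|^2e^{-\psi}\le C_{\mathcal O}\int|h|^2e^{-\psi}$.
\end{theorem}

\begin{theorem}[\cite{Yom}]\label{thm:yom}
Let $\phi$ be a real function on the unit ball of $\R^n$, with $C^{2n}$ norm at most $1$, and let $0<\delta<1$. The set $\phi(\{|d\phi|\le\delta\})$ is covered by $C_n\delta^{-1/2}$ intervals of length $\delta$.
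\end{theorem}

\end{document}
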